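\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{A sharp divergence theorem for eigenfunction expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every closed manifold of dimension at least two has a smooth metric for which the eigenfunction expansion of some continuous function diverges on a set of positive measure, at any rate that the Rademacher--Menshov theorem allows. Carleson's theorem also fails on $\T^d$, $d\ge3$, for summation over the dilates of a smooth strictly convex body. For the Schr\"odinger equation, the optimal Sobolev exponent for pointwise convergence on all closed $d$-manifolds is $1-\Theta(1/d)$.
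\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed Riemannian manifold, and let $e_j$ be an orthonormal basis of eigenfunctions, $-\Delta e_j=\lambda_j^2e_j$. The partial sums of $f\in L^2(X)$ are
\[
S_\lambda f=\sum_{\lambda_j\le\lambda}\langle f,e_j\rangle e_j .
\]
How much regularity is needed for $S_\lambda f\to f$ almost everywhere? On the circle none is needed, by Carleson's theorem \cite{C66}. On any $X$, the Rademacher--Menshov theorem and Weyl's law show that
\begin{equation}\label{RM}
\sum_j\log^2(2+\lambda_j)\,|\langle f,e_j\rangle|^2<\infty
\end{equation}
is sufficient, and that $S_\lambda f=o(\log\lambda)$ almost everywhere for every $f\in L^2$; see \cite{KS,Me}. We prove that both bounds are optimal in every dimension above one.

\begin{theorem}\label{main}
Let $X$ be a closed smooth manifold of dimension $d\ge2$. There are a smooth metric on $X$ and a nonempty open set $\Omega\subset X$ with the following properties. Let $w:[0,\infty)\to[1,\infty)$ be any nondecreasing function with $w(\lambda)=o(\log\lambda)$.
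\begin{enumerate}
\item[(a)] There is a continuous $f$ with $\sum_jw(\lambda_j)^2|\langle f,e_j\rangle|^2<\infty$ such that $\limsup_{\lambda\to\infty}|S_\lambda f|=\infty$ almost everywhere on $\Omega$.
\item[(b)] There is a continuous $f$ such that $\limsup_{\lambda\to\infty}|S_\lambda f|/w(\lambda)=\infty$ almost everywhere on $\Omega$.
\end{enumerate}
On $S^2$ the metric may be taken arbitrarily $C^\infty$-close to the round one.
\end{theorem}

The extension of Carleson's theorem to multiple Fourier series and spectral expansions is an old problem; see the surveys \cite{AIN}. It is also one of the motivations for restriction theory and for the maximal Bochner--Riesz problem \cite{LW}. On $\T^d=(\R/2\pi\Z)^d$ it is usually posed for the sums
\[
S^K_Rf(x)=\sum_{\xi\in RK\cap\Z^d}\widehat f(\xi)e^{i\xi\cdot x},
\]
where $K$ is a convex body with $0$ in its interior. Fefferman \cite{F1} proved convergence for $f\in L^2$ when $K$ is a polytope. He also proved divergence for sums over all rectangles \cite{F2}, but rectangles do not form a nested family. We know of no earlier counterexample for the dilates of one convex body, or for the Laplacian of a smooth metric.

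\begin{theorem}\label{convex}
Let $d\ge3$. There is $f\in C(\T^d)$ with $\limsup_{R\to\infty}|S_R^Kf|=\infty$ almost everywhere in each of the following cases.
\begin{enumerate}
\item[(a)] $K$ has a boundary point at which its tangent cone is not polyhedral. An example is $K=\{(\xi_1^2+\xi_2^2)^{1/2}+|\xi_3|\le1\}$.
\item[(b)] $K$ belongs to a certain residual set of convex bodies, in the Hausdorff metric.
\item[(c)] $K$ is a certain symmetric, strictly convex body with $C^\infty$ boundary, whose Gaussian curvature is positive except at two antipodal points.
\end{enumerate}
\end{theorem}

The same mechanism works for operators with constant coefficients. Let $A(\xi)$ be a real symmetric $r\times r$ matrix of quadratic forms, positive definite for $\xi\neq0$. Suppose that $A(\xi_0)$ has an eigenvalue of multiplicity exactly two. In an orthonormal basis of the eigenspace, write the compression of $dA_{\xi_0}$ as
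\begin{equation}\label{cone}
\begin{pmatrix}\ell+c&a\\ a&\ell-c\end{pmatrix},
\end{equation}
with linear forms $\ell,a,c$. We call $\xi_0$ a \emph{conical point} if $a$ and $c$ are linearly independent. For example, $(0,0,1)$ is a conical point of
\[
A(\xi)=|\xi|^2I+\eps\,\xi_3\begin{pmatrix}\xi_1&\xi_2\\ \xi_2&-\xi_1\end{pmatrix},\qquad 0<\eps<2,
\]
which is an arbitrarily small perturbation of the Laplacian.

\begin{theorem}\label{system}
If $A$ has a conical point, then there is $f\in C(\T^d;\mathbb C^r)$ whose spectral partial sums $\sum_\xi 1_{[0,\lambda]}(A(\xi))\widehat f(\xi)e^{i\xi\cdot x}$ are unbounded almost everywhere.
\end{theorem}

These theorems do not decide the case of the Euclidean ball, which is the scalar Laplacian on $\T^d$. That case remains open, and our constructions do not apply to it.

Carleson's other convergence problem asks when $e^{it\Delta}f\to f$ almost everywhere as $t\to0$. On $\R^d$ the critical Sobolev exponent is $\frac d{2(d+1)}$, by work of Bourgain \cite{Bo}, Du--Guth--Li \cite{DGL} and Du--Zhang \cite{DZ}. The endpoint is treated in \cite{OA}. On $\T^d$, $d\ge2$, the exponent is $\frac d{d+2}$ \cite{CLS,CGZ,GT}. On a general closed manifold of dimension $d\ge4$, the best sufficient condition we know of is $s>1$; see \cite{WZ}. Like \eqref{RM}, it uses only orthogonality. Unlike \eqref{RM}, it can always be improved.

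Let $s_d$ be the infimum of those $s$ for which $e^{it_n\Delta}f\to f$ almost everywhere, for every closed $d$-manifold, every $f\in H^s$ and every sequence $t_n\to0$.

\begin{theorem}\label{schr}
For $d\ge4$,
\[
1-\frac1{2(d-2)}\le s_d\le1-\frac1{3(d+1)}.
\]
In particular $s_d>\frac d{d+2}$, so the torus is not the worst case.
\end{theorem}

We now describe the ideas behind Theorems \ref{main}--\ref{system}. On the round sphere the eigenvalue $k(k+1)$ has large multiplicity. A tiny change of the metric splits it, and the new eigenfunctions are governed by a matrix. We show that a perturbation supported in a thin annulus can produce any prescribed Hermitian matrix on $k^{1/100}$ of the harmonics. We choose the new eigenfunctions to be translates of a Dirichlet kernel. The partial sums of a single harmonic in this basis are truncated discrete Hilbert transforms, so they reach size $\log k$. This is a form of Menshov's example \cite{KS}. Prescribing part of a spectrum by perturbing a multiple eigenvalue is an idea of Colin de Verdi\`ere \cite{CdV}.

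The difficulty is that the first perturbation destroys the multiplicity needed for the second. To avoid this, we use harmonics that are confined to a band around the equator, and we narrow the band at each step. Each new family then decays before it reaches the earlier perturbations.

On the torus we use the binary tree with which Olevskii and Ulyanov rearranged the Haar system \cite{KS}. Karagulyan \cite{Ka} realized this tree with frequencies in sectors, and Guo, Roos, Seeger and Yung \cite{GRSY} realized it with a family of parabolas. Our observation is that a suitable family of curves occurs among the plane sections of the dilates of a single convex body.

Section \ref{s2} reduces divergence to lower bounds for maximal functions. Sections \ref{s3}--\ref{s5} prove Theorem \ref{main}, and Sections \ref{s6}--\ref{s7} prove Theorems \ref{convex} and \ref{system}. Section \ref{s8} proves Theorem \ref{schr}.

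\section{Main maximal inequality}\label{s2}

We use the following standard form of the condensation of singularities.

\begin{lemma}\label{baire}
Let $\Omega$ be a finite measure space and $\mathcal B$ a Banach space. Let $T_\alpha$ be countably many linear maps from $\mathcal B$ to measurable functions on $\Omega$, with $f\mapsto T_\alpha f(x)$ continuous for each $x$. Put $T^*f=\sup_\alpha|T_\alpha f|$. Suppose that $T^*f<\infty$ almost everywhere for a dense set of $f$. Suppose also that for all $A,\eta>0$ there is $f$ with $\|f\|\le1$ and $|\{T^*f\le A\}|<\eta$. Then $T^*f=\infty$ almost everywhere for some $f\in\mathcal B$.
\end{lemma}

\begin{proof}
The set $E_{A,\eta}=\{f:|\{T^*f\le A\}|\ge\eta\}$ is closed. Indeed, if $f_n\to f$, then $T^*f\le A$ on $\limsup_n\{T^*f_n\le A\}$. Suppose that $E_{A,\eta}$ contains a closed ball of radius $\delta$. We may take its center $f_0$ in the dense set, and choose $A'$ with $|\{T^*f_0>A'\}|<\eta/2$. Then every $f$ in the unit ball satisfies $T^*f\le(A+A')/\delta$ on a set of measure at least $\eta/2$, a contradiction. Now apply Baire's theorem to the sets $E_{n,1/n}$.
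\end{proof}

\begin{proposition}\label{block}
Let $X$ be as in Theorem \ref{main}. There are a smooth metric, a nonempty open set $\Omega$, constants $c,C>0$, integers $k_n\to\infty$ and functions $F_n\in C^\infty(X)$ such that
\[
\|F_n\|_\infty\le C,\qquad\|\nabla F_n\|_2\le Ck_n,
\]
and, for $\eta\in\{1,\frac12,\dots,\frac1n\}$,
\[
\Big|\Big\{x\in\Omega:\ \sup_{\lambda\le2k_n}|S_\lambda F_n(x)|\le c\eta\log k_n\Big\}\Big|\le C\eta .
\]
\end{proposition}

This implies Theorem \ref{main}. For (b), apply Lemma \ref{baire} to $\mathcal B=C(X)$ and $T_j=S_{\lambda_j}/w(\lambda_j)$. Smooth functions are dense and have uniformly convergent expansions.

For (a), take $T_j=S_{\lambda_j}$, and let $\mathcal B$ be the closure of $C^\infty(X)$ in the norm $\|f\|_\infty+\|w(\sqrt{-\Delta})f\|_2$. For $\lambda>k_n^2$ we have $w(\lambda)^2\lesssim k_n^{-2}\lambda^2$. Hence $\|F_n\|_{\mathcal B}\lesssim w(k_n^2)=o(\log k_n)$, and the lemma applies again.

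\section{Spherical harmonics in a band}\label{s3}

In Mercator coordinates $(t,\varphi)\in\R\times\T$, the round metric is
\[
g_0=\sech^2t\,(dt^2+d\varphi^2).
\]
Let $\Delta_0$ be its Laplacian. Fix $\tau\in(1,2)$, let $k$ be large, and put
\[
\mu=\sech\tau,\qquad\Lambda=k(k+1),\qquad M=\lfloor k^{1/100}\rfloor,\qquad q=2M .
\]
Choose an integer $m_0$ with $|m_0-\mu k|\le1$ and $k-m_0$ even. Let $\mathcal H_k$ be the eigenspace of $-\Delta_0$ with eigenvalue $\Lambda$, and let $\Pi$ be the projection onto it. For $|j|\le3M$ put $m_j=m_0+qj$, and let
\[
Y_j=y_j(t)e^{im_j\varphi}\in\mathcal H_k
\]
have norm one, with $y_j(0)>0$. The function $y_j$ is a multiple of $P_k^{m_j}(\tanh t)$. It is even, and it solves $y''+(\Lambda\sech^2t-m_j^2)y=0$. For $|t|<\tau$ define
\[
b(t)=\frac1\pi(\sech^2t-\mu^2)^{-1/4},\qquad
\psi(t)=\int_0^t\frac{\mu\,ds}{(\sech^2s-\mu^2)^{1/2}} .
\]
On compact subintervals of $(-\tau,\tau)$ and for large $k$, define also
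\[
\Phi(t)=\int_0^t(\Lambda\sech^2s-m_0^2)^{1/2}ds .
\]
In Sections \ref{s3} and \ref{s4}, implied constants may depend on $\tau$ and on fixed intervals and cutoffs.

\begin{lemma}\label{wkb}
Uniformly for $|j|\le3M$ and $t$ in a compact subset of $(-\tau,\tau)$,
\[
y_j(t)=b(t)\cos\big(\Phi(t)-qj\psi(t)\big)+O(M^4/k).
\]
\end{lemma}

\begin{proof}
Put $Q=\Lambda\sech^2t-m_j^2$. Since $y_j'(0)=Q'(0)=0$, the Liouville--Green approximation \cite[Ch.~6]{Ol} gives
\[
\frac{y_j(t)}{y_j(0)}=\Big(\frac{Q(0)}{Q(t)}\Big)^{1/4}\cos\int_0^t\sqrt Q+O(1/k).
\]
As $|qj|\le6M^2$, Taylor's formula gives $\int_0^t\sqrt Q=\Phi-qj\psi+O(M^4/k)$. For $k-m$ even we have the classical formulas
\[
|P_k^m(0)|=\frac{(k+m-1)!!}{(k-m)!!},\qquad\int_{-1}^1(P_k^m)^2=\frac2{2k+1}\frac{(k+m)!}{(k-m)!}.
\]
With Wallis' formula they give $y_j(0)=\pi^{-1}(1-\mu^2)^{-1/4}+O(M^2/k)$.
\end{proof}

Outside the band $|t|\le\tau$ the harmonics decay, and so do the correction terms that we will need. Call a smooth function $u$ on $S^2$, depending on $k$, \emph{confined} if
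\begin{itemize}
\item $\|u\|_2\le k^{O(1)}$;
\item its frequencies in $\varphi$ lie among the $m_j$;
\item $\|u\|_{L^2(|t|\ge\tau')}=O(k^{-\infty})$ for every $\tau'>\tau$.
\end{itemize}

\begin{lemma}\label{conf}
Suppose that $u$ satisfies the first two conditions and that $h=(-\Delta_0-\Lambda)u$ is confined. Then $u$ is confined, and $\|\nabla u\|_{L^2(|t|\ge\tau')}=O(k^{-\infty})$ for every $\tau'>\tau$.
\end{lemma}

\begin{proof}
Let $\omega(t)$ be smooth and real, zero near $[-\tau,\tau]$, and equal to $1$ for large $|t|$. Integration by parts gives
\[
\|\nabla(\omega u)\|_2^2-\Lambda\|\omega u\|_2^2=\|u\nabla\omega\|_2^2+\operatorname{Re}\langle\omega h,\omega u\rangle .
\]
On the support of $\omega$ we have $m_j^2\cosh^2t\ge(1+c)\Lambda$ for some $c>0$. The $\varphi$-derivative alone therefore gives $\|\nabla(\omega u)\|_2^2\ge(1+c)\Lambda\|\omega u\|_2^2$. It follows that
\[
\|\nabla(\omega u)\|_2+k\|\omega u\|_2\lesssim\|u\nabla\omega\|_2+\|\omega h\|_2 .
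\]
Apply this to a chain of nested cutoffs. Each step gains a factor $k^{-1}$.
\end{proof}

In particular every $Y_j$ is confined. If $h\perp\mathcal H_k$ is confined, then $z=(-\Delta_0-\Lambda)^{-1}h\in\mathcal H_k^\perp$ satisfies $\|z\|_2\le\|h\|_2$ and has the same frequencies in $\varphi$. So the lemma applies to $z$ as well.

\section{Splitting an eigenvalue}\label{s4}

\begin{lemma}\label{split}
Let $J\subset(0,\tau)$ be a fixed compact interval, and let $k$ be large. Let $A$ be a Hermitian $M\times M$ matrix with $|A_{ij}|\le M$. There is a real smooth function
\[
W=\sum_{|l|<M}W_l(t)e^{iql\varphi},
\]
supported in $J\times\T$, with $\|W\|_{C^r}\lesssim_rk^{r+1}$ for every $r$, such that
\[
\Pi(WY_j)=\sum_{i=1}^MA_{ij}Y_i\qquad(1\le j\le M).
\]
\end{lemma}

\begin{proof}
Extend $A$ by zero to all integer indices. For $0\le l<M$ we will find $W_l$ such that
\begin{equation}\label{lin}
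2\pi\int W_l\,y_j\,y_{j+l}\sech^2t\,dt=A_{j+l,j}\qquad(|j|\le2M).
\end{equation}
We then put $W_{-l}=\overline{W_l}$. The left side of \eqref{lin} is $\langle WY_j,Y_{j+l}\rangle$. Since $A$ is Hermitian, the corresponding identities for negative $l$ and $1\le j\le M$ follow. This proves the claim, because $WY_j$ is orthogonal to all harmonics whose frequency is not $m_{j+l}$ for some $|l|<M$.

Fix a nonzero $\chi_0\ge0$ in $C_c^\infty(J)$, and take
\[
W_l=\chi_0\sum_{|i|\le2M}c_i\cos\big(2\Phi-q(2i+l)\psi\big).
\]
Then \eqref{lin} is a square linear system for the $c_i$, with a real matrix $G$. By Lemma \ref{wkb},
\[
y_jy_{j+l}=\tfrac12b^2\big[\cos(2\Phi-q(2j+l)\psi)+\cos(ql\psi)\big]+O(M^4/k)
\]
on $J$. There $\Phi'\sim k$, so every term that still contains $\Phi$ contributes $O(1/k)$ after an integration by parts. Thus
\[
G_{ji}=\frac\pi2\int\chi_0b^2\sech^2t\,\cos\big(2q(i-j)\psi\big)\,dt+O(M^4/k).
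\]
For $i=j$ the main term is a positive constant $\gamma_0$. For $i\ne j$ it is $O(q^{-2}|i-j|^{-2})$, because $\psi'>0$. Schur's test gives $\|G-\gamma_0I\|\lesssim q^{-2}+M^5/k$. So $G$ has a bounded inverse and $|c_i|\lesssim M^{3/2}$. This gives the bounds on $W$. The function $W_0$ is real because the diagonal of $A$ is real.
\end{proof}

We apply the lemma to the orthonormal system
\[
v_p=M^{-1/2}\sum_{j=1}^Me^{-2\pi ijp/M}Y_j\qquad(1\le p\le M),
\]
choosing $A$ so that
\begin{equation}\label{eig}
\Pi(Wv_p)=-p\,v_p .
\end{equation}
Note that $Y_M=M^{-1/2}\sum_pv_p$. The partial sums of this expansion involve the functions
\[
D_p(\theta)=\frac1M\sum_{r=1}^p\sum_{j=1}^Me^{ij(\theta-\theta_r)},\qquad\theta_r=\frac{2\pi r}M .
\]

\begin{lemma}\label{dir}
Let $0<\eta\le1$, and let $M$ be large in terms of $\eta$. Suppose that $\theta\in[\eta,2\pi-\eta]$ and $|e^{iM\theta}-1|\ge\eta$. Put $p=\lfloor M\theta/2\pi\rfloor$. Then $|D_p(\theta)|\ge\frac\eta{10}\log M$. Moreover $|D_p(\theta')|\lesssim1/\eta$ whenever $\theta'\in\T$ is at distance at least $\eta$ from both $0$ and $\theta$.
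\end{lemma}

\begin{proof}
Summing the geometric series gives
\[
D_p(\theta)=\frac{e^{iM\theta}-1}{2M}\sum_{r=1}^p\Big(1-i\cot\frac{\theta-\theta_r}2\Big).
\]
For $0<\alpha\le2\pi-\eta$ we have $\cot(\alpha/2)=2/\alpha+O(1/\eta)$. So the sum of the cotangents is at least $\frac M\pi\log p-O(M/\eta)$. Since $p\gtrsim\eta M$, the lower bound follows.

The point $\theta'$ is at distance at least $\eta$ from one of the arcs $(0,\theta]$ and $(\theta,2\pi]$. In the first case, every term of the formula for $D_p(\theta')$ is $O(1/(\eta M))$. In the second case, the same is true for $D_M(\theta')-D_p(\theta')$, and $D_M(\theta')=e^{iM\theta'}$.
\end{proof}

\section{The metric and its partial sums}\label{s5}

We now prove Proposition \ref{block}.

\subsection{Construction}
Put $\tau_n=1+2^{-n}$, and fix compact intervals $J_n\subset(\tau_{n+1},\tau_n)$. Choose $\zeta_n\in C_c^\infty(-2,2)$ equal to $1$ near $[-\tau_n,\tau_n]$ and vanishing on $J_1,\dots,J_{n-1}$.

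At stage $n$ we use Sections \ref{s3} and \ref{s4} with $\tau=\tau_n$, $J=J_n$ and a large $k=k_n$. Let $W^{(n)}$ be the resulting function satisfying \eqref{eig}. Put $\eps_n=k_n^{-n-L}$, where $L$ is a large constant. Take $k_n$ so large that
\[
\|\eps_nW^{(n)}\|_{C^n}\le2^{-n-1}\qquad\text{and}\qquad\|\eps_nW^{(n)}\|_\infty\le2^{-n}\eps_j^2\quad(j<n).
\]
Finitely many further requirements that $k_n$ be large appear below. None of them involves the later stages. The function
\[
\mathcal W=\sum_n\eps_nW^{(n)}
\]
is smooth, and $|\mathcal W|\le\frac12$.

Embed $(-3,3)\times\T\times\T^{d-2}$ in a coordinate chart of $X$. Let $g$ be any smooth metric on $X$ that equals
\[
(1+\mathcal W)g_0+g_{\T^{d-2}}\qquad\text{on }|t|\le2 .
\]
Let $\Omega=\{|t|<1\}$. On $S^2$ we simply take $g=(1+\mathcal W)g_0$, which is as close to $g_0$ as we wish if $L$ and the $k_n$ are large.

For functions of $(t,\varphi)$ supported in $|t|<2$ we have $\Delta_g=(1+\mathcal W)^{-1}\Delta_0$. Their $L^2$ norms on $X$ and on $S^2$ are uniformly comparable.

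\subsection{Quasimodes}
Fix $n$ and drop it from the notation. On the support of $\zeta$,
\begin{equation}\label{Wloc}
\mathcal W=\eps W+O(\eps^2).
\end{equation}
Below, exponents in $k^C$ are absolute, and constants depending on $n$ are absorbed by taking $k$ large. Errors $O(k^{-\infty})$ are eventually smaller than $\eps^2$.

By \eqref{eig}, the function $(W+p)v_p$ is orthogonal to $\mathcal H_k$. It is also confined. Define
\[
z_p=\Lambda(-\Delta_0-\Lambda)^{-1}(W+p)v_p,\qquad u_p=\zeta(v_p+\eps z_p),\qquad\nu_p=\Lambda(1+\eps p).
\]
Then $\|z_p\|_2\le k^C$. The terms of order $1$ and $\eps$ cancel in
\[
\big(-\Delta_0-\nu_p(1+\eps W)\big)(v_p+\eps z_p).
\]
By Lemma \ref{conf}, the commutator with $\zeta$ contributes $O(k^{-\infty})$. Together with \eqref{Wloc}, this gives
\begin{equation}\label{quasi}
\|(-\Delta_g-\nu_p)u_p\|_2\le\eps^2k^C .
\end{equation}

Let $E_p$ be the spectral projection of $-\Delta_g$ for the interval
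\[
\big(\Lambda(1+\tfrac12\eps),\ \Lambda(1+(p+\tfrac12)\eps)\big].
\]
Each $\nu_r$ is at distance at least $\eps$ from the endpoints, and lies in the interval exactly when $r\le p$. By \eqref{quasi} and the spectral theorem,
\[
\|E_pu_r-1_{r\le p}\,u_r\|_2\le\eps k^C .
\]
Since $u_r=\zeta v_r+O_{L^2}(\eps k^C)$, we conclude that
\begin{equation}\label{EY}
\Big\|E_p(\zeta Y_M)-M^{-1/2}\sum_{r\le p}\zeta v_r\Big\|_2\le\eps k^C .
\end{equation}

\subsection{A bounded function}
The harmonic $Y_M$ is large near $|t|=\tau$, so we cut it off. Fix a nonzero $\chi\in C_c^\infty(-\frac12,\frac12)$ with $0\le\chi\le1$, independent of $n$. Put
\[
F=\chi(t)Y_M,\qquad\gamma=\langle F,Y_M\rangle_{S^2}.
\]
We have $b\ge1/\pi$, and $b$ is bounded on $[-\frac12,\frac12]$ uniformly in $n$. So Lemma \ref{wkb} gives $\|F\|_\infty\le C$ and $\gamma\ge c$ for large $k$, with constants independent of $n$. Also $\|\nabla F\|_2\le Ck$.

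The function $F-\gamma Y_M$ is confined. It is orthogonal to $\mathcal H_k$, since it has a single frequency in $\varphi$. So it equals $(-\Delta_0-\Lambda)z$ with $z$ confined and $\|z\|_2\le1$. By Lemma \ref{conf} and \eqref{Wloc},
\[
F-\gamma\zeta Y_M=(-\Delta_g-\Lambda)(\zeta z)+O_{L^2}(\eps k^C).
\]
The operator $E_p(-\Delta_g-\Lambda)$ has norm at most $\eps k^3$. Combining this with \eqref{EY} and summing over $p$, we get
\begin{equation}\label{EF}
\Big\|\max_p\Big|E_pF-\gamma M^{-1/2}\sum_{r\le p}v_r\Big|\Big\|_{L^2(\Omega)}\le\eps k^C\le k^{-1},
\end{equation}
provided that $L$ is large.

\subsection{The lower bound}
Put $\theta^\pm=q(\varphi\pm\psi(t))$. On $\Omega$, Lemma \ref{wkb} gives
\[
M^{-1/2}\sum_{r\le p}v_r=\tfrac12b(t)e^{im_0\varphi}\big[e^{i\Phi}D_p(\theta^-)+e^{-i\Phi}D_p(\theta^+)\big]+O(M^5/k).
\]
Let $\eta\in\{1,\dots,\frac1n\}$. We claim that the hypotheses of Lemma \ref{dir}, with $\theta=\theta^-$ and $\theta'=\theta^+$, fail only on a subset of $\Omega$ of measure $O(\eta)$. Indeed, for each $t$, both $\theta^-$ and $\theta^+$ are uniformly distributed as $\varphi$ varies. Also $\theta^+-\theta^-=2q\psi(t)$ becomes equidistributed modulo $2\pi$ as $k\to\infty$, because $\psi'>0$.

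Outside this subset there is a $p$ for which the expression in brackets has modulus at least $\frac\eta{20}\log M$, once $k$ is large. By \eqref{EF} and Chebyshev's inequality,
\[
\max_p|E_pF|\ge c\eta\log k
\]
outside a subset of $\Omega$ of measure $C\eta$, with $c$ and $C$ independent of $n$. Each $E_p$ is a difference of two operators $S_\lambda$ with $\lambda\le2k$. This proves Proposition \ref{block}, and with it Theorem \ref{main}.

\section{Trees of frequencies}\label{s6}

Let $\mathcal T_n$ be the set of words in the letters $\pm1$ of length less than $n$, including the empty word. Write $J\prec I$ if $J$ is a proper initial segment of $I$. For any word $I$ put $\beta(I)=\sum_iI_i2^{-i}$. If $J\prec I$, then $\beta(J)<\beta(I)$ exactly when the letter of $I$ following $J$ is $+1$.

\begin{definition}
An \emph{$(n,D)$-tree} for a real function $\rho$ consists of vectors $\xi_*$ and $\xi_I$, $I\in\mathcal T_n$, such that the clusters
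\[
\mathcal C_I=\Big\{\xi_*+\xi_I+\sum_{J\prec I}k_J\xi_J:\ k_J\in\Z,\ |k_J|\le D\Big\}
\]
satisfy $\max_{\mathcal C_I}\rho<\min_{\mathcal C_{I'}}\rho$ whenever $\beta(I)<\beta(I')$.
\end{definition}

The definition consists of finitely many strict inequalities. So for continuous $\rho$ it is stable under small changes of the vectors and of $\rho$. A tree restricts to a tree with smaller $n$ and $D$.

\begin{lemma}\label{tree}
Let $B\ge2$, and let $n$ be large in terms of $B$. There are an integer $D$ and trigonometric polynomials $G_I=p_I(\theta)e^{i\theta_I}$ on $\T^{\mathcal T_n}$ with the following properties. Each $p_I$ depends only on the $\theta_J$ with $J\prec I$, and has degree at most $D$ in each of them. The sum $G=\sum_IG_I$ satisfies $|G|\le B+1$. The open set
\[
O=\Big\{\theta:\ \max_y\Big|\sum_{\beta(I)<y}G_I(\theta)\Big|>\frac{\sqrt n}5\Big\}
\]
has probability at least $1-2B^{-2}$.
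\end{lemma}

\begin{proof}
Start from the empty word $I^0$, and obtain $I^{m+1}$ from $I^m$ by appending the sign of $\cos\theta_{I^m}$. The angles $\theta_{I^0},\dots,\theta_{I^{n-1}}$ are independent and uniform. Put $Z_m=n^{-1/2}\sum_{j<m}e^{i\theta_{I^j}}$.

For $I$ of length $m$, let $A_I$ be the event that $I^m=I$ and $|Z_j|\le B$ for all $j\le m$. It depends only on the $\theta_J$ with $J\prec I$. Define $H_I=n^{-1/2}1_{A_I}e^{i\theta_I}$. Then $\sum_IH_I$ is the walk $Z$ stopped when it first leaves the disc of radius $B$. So $|\sum_IH_I|\le B+1$.

By Kolmogorov's inequality, the walk leaves the disc with probability at most $B^{-2}$. If it does not, then
\[
\operatorname{Re}\sum_{\beta(I)<\beta(I^n)}H_I=n^{-1/2}\sum_{m<n}\max(\cos\theta_{I^m},0).
\]
Each summand on the right has mean $1/\pi$. So the right side exceeds $\sqrt n/4$ outside an event of probability $O(1/n)$.

Let $G_I$ be the Fej\'er mean of $H_I$, of order $D$ in every variable. This preserves the bound on the sum, and $G_I\to H_I$ in $L^2$ as $D\to\infty$.
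\end{proof}

\begin{proposition}\label{treediv}
If the gauge $\rho$ of $K$ has an $(n,D)$-tree for all $n$ and $D$, then the conclusion of Theorem \ref{convex} holds for $K$.
\end{proposition}

\begin{proof}
Take $B,n,D,G$ from Lemma \ref{tree}, and let $D'$ be large. Perturb a tree so that its vectors are rational and satisfy no nontrivial relation $\sum k_I\xi_I=0$ with integers $|k_I|\le D'$. Since $\rho$ is homogeneous, we may clear denominators and assume that the vectors are in $\Z^d$.

As $D'\to\infty$, the distribution of $\theta(x)=(\xi_I\cdot x)_I$ converges weakly to Haar measure, as one sees from its Fourier coefficients. Since $O$ is open, we can arrange that $\theta(x)\in O$ with probability at least $1-3B^{-2}$. Put
\begin{equation}\label{deff}
f(x)=e^{i\xi_*\cdot x}G(\theta(x)).
\end{equation}
The term of $f$ coming from $G_I$ has spectrum in $\mathcal C_I$. Therefore each sum $e^{i\xi_*\cdot x}\sum_{\beta(I)<y}G_I(\theta(x))$ is one of the $S_R^Kf$.

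So $\|f\|_\infty\le B+1$, while $\sup_R|S_R^Kf|>\sqrt n/5$ with probability at least $1-3B^{-2}$. We may take $B$ large and then $n$ as large as we like. Now apply Lemma \ref{baire} to $C(\T^d)$.
\end{proof}

\section{Convex bodies and conical points}\label{s7}

All of our trees come from the next lemma. Its model case is
\[
h_0(c,a)=(a^2+c^2)^{1/2}-c .
\]
The level curves of $h_0$ are parabolas, and its gradient tends to zero along each of them.

\begin{lemma}\label{plane}
Let $h(c,a)$ be convex and positively homogeneous of degree one on $\R^2$. Suppose that $\phi(s)=h(1,s)$ satisfies $\phi(0)=\phi'(0+)=0$, and that $\phi(s)>0$ for $s>0$. Then for all $n,D$ and $\delta>0$, the function $h$ has an $(n,D)$-tree with $\xi_*=0$ whose clusters lie in $\{0<a<\delta c\}\cap\{h>1\}$.
\end{lemma}

\begin{proof}
We choose $\xi_I$ by induction on the length of $I$, so that
\[
|h-3-\beta(I)|<2^{-n-1}\qquad\text{on }\mathcal C_I .
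\]
This suffices, since the numbers $\beta(I)$ lie in $(-1,1)$ and are $2^{-n}$-separated. Take
\[
\xi_I=\frac{3+\beta(I)}{\phi(s)}\,(1,s),
\]
so that $h(\xi_I)=3+\beta(I)$. The finite set $\mathcal C_I-\xi_I$ is already fixed. As $s\to0+$, both coordinates of $\xi_I$ tend to infinity, because $\phi(s)=o(s)$. So $\mathcal C_I$ eventually lies in the sector $\{0<a<2sc\}$.

The gradient of $h$ is $(\phi(u)-u\phi'(u),\phi'(u))$ with $u=a/c$, wherever it exists. Hence the Lipschitz constant of $h$ on that sector tends to zero with $s$. Any small enough $s$ will do.
\end{proof}

\subsection{Proof of Theorem \ref{convex}(a)}
Let $\xi_0\in\partial K$ be the given point, and put
\[
h(\eta)=\lim_{t\to0+}t^{-1}\big(\rho(\xi_0+t\eta)-1\big).
\]
This function is convex and positively homogeneous. It satisfies $h(\eta+s\xi_0)=h(\eta)+s$ for all real $s$, and the tangent cone is $\{h\le0\}$. Any tree $(0,\xi_I)$ for $h$ gives the tree $(\xi_0,t\xi_I)$ for $\rho$ when $t$ is small.

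Klee \cite{Kl} proved that a convex body is a polytope if all its two-dimensional sections through a fixed interior point are polygons. Apply this to $\{h+C\|\cdot\|_{\ell^1}\le1\}$ with $C$ large. If $h$ were piecewise linear on every $2$-plane, it would be piecewise linear on $\R^d$, and the tangent cone would be polyhedral.

So $h$ fails to be piecewise linear on some $2$-plane. By compactness of the circle of directions, there are $u,v$ such that $s\mapsto h(u+sv)$ is not affine on any interval $[0,\delta]$. After adding multiples of $\xi_0$ to $u$ and $v$, this convex function and its right derivative vanish at $0$. It is then positive for $s>0$. Lemma \ref{plane} applies to $h(cu+av)$, and Proposition \ref{treediv} completes the proof.

\subsection{Proof of Theorem \ref{convex}(b)}
For fixed $n$ and $D$, the bodies whose gauge has an $(n,D)$-tree form an open set. By the preceding proof, it is enough to show that bodies with a non-polyhedral tangent cone are dense.

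Given $K$, let $K'$ be its closed $\delta$-neighborhood. This body has a unique supporting hyperplane at each boundary point. Take a point $p$ just outside $K'$, and form the convex hull of $K'\cup\{p\}$. Its tangent cone at $p$ is pointed. Every boundary ray of the cone touches $K'$, and so lies in only one supporting hyperplane. When $d\ge3$, a pointed polyhedral cone does not have this property along its extreme rays.

\subsection{Proof of Theorem \ref{convex}(c)}
We first construct a building block. Given $n$ and $r>0$, we find $r'\in(0,r/2)$ and a smooth, even, convex function $\psi\ge0$ on $\R^{d-1}$ such that
\begin{itemize}
\item $\psi=0$ on $B(0,r')$, and its Hessian is positive definite for $|\xi|>r'$;
\item $\psi$ has an $(n,n)$-tree whose clusters lie in $B(0,r)$.
\end{itemize}

Regard $h_0$ as a function of the first two coordinates, and take a tree for it from Lemma \ref{plane}. For $p=(P,0,\dots,0)$ put
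\[
\psi^0(\xi)=(h_0(p+\xi)-1)_++(h_0(p-\xi)-1)_+ .
\]
This function is even and convex, and it vanishes near $0$. For each $\eta$ in the clusters, $h_0(2p-\eta)\to0$ as $P\to\infty$. So $\psi^0(\eta-p)=h_0(\eta)-1$ when $P$ is large, and $\psi^0$ has a tree with $\xi_*=-p$.

Mollify $\psi^0$ slightly with an even kernel, and rescale so that the clusters lie in $B(0,r)$. Choose $r'$ so that the result vanishes on $B(0,r')$. Finally add a small multiple of $\omega(|\xi|)$, where $\omega$ is smooth, $\omega=0$ on $[0,r']$, and $\omega''>0$ on $(r',\infty)$. This gives $\psi$.

Starting from $r_1=1$, let $\psi_n$ be the block for $n$ and $r_n$, and put $r_{n+1}=r_n'$. With small coefficients $\eps_n>0$, define
\[
K=\Big\{(\xi',\xi_d):\ \xi_d^2+\sum_n\eps_n\psi_n(\xi')\le1\Big\}.
\]
Let $K_n$ be defined by the first $n$ terms, and let $\rho_n$ be its gauge. For $|\xi'|<r_n$, the number $\rho=\rho_n(\xi',1)\ge1$ solves
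\[
1-\rho^{-2}=\eps_n\psi_n(\xi'/\rho),
\]
because the earlier blocks vanish on $B(0,r_n)$. Hence $\rho_n(\xi',1)=1+\frac12\eps_n\psi_n(\xi')+O_n(\eps_n^2)$. So $\rho_n$ has an $(n,n)$-tree if $\eps_n$ is small. This tree survives in $K$ if the later coefficients are small enough.

We also take the $\eps_n$ so small that the series converges locally in $C^\infty$. The defining function of $K$ is then smooth, even and convex, and its Hessian is positive definite wherever $\xi'\ne0$. So $K$ has the stated properties, and Proposition \ref{treediv} applies.

\subsection{Proof of Theorem \ref{system}}
Let $\lambda_0$ be the double eigenvalue. In a conic neighborhood of $\xi_0$, let $\rho(\xi)$ be the larger of the two eigenvalues that come from it. Euler's identity gives $a(\xi_0)=c(\xi_0)=0\ne\ell(\xi_0)$, so the forms $\ell,a,c$ are independent. We can therefore use $(c,a)$ as coordinates on a $2$-plane on which $\ell=-c$.

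For $\eta$ in this plane, first-order perturbation theory gives
\[
\rho(\xi_0+t\eta)=\lambda_0+t\,h_0(c,a)+o(t)\qquad(t\to0+).
\]
If $\eta\neq0$, this eigenvalue is simple for small $t$, and its eigenvector tends to the top eigenvector of \eqref{cone}. When $0<a<\delta c$, the latter is within $O(\delta)$ of the first basis vector $v_0$.

Lemma \ref{plane} now gives a tree for $\rho$ such that, at each point $\xi$ of its clusters, there is a unit eigenvector $v(\xi)$ for $\rho(\xi)$ with $|v(\xi)-v_0|\lesssim\delta$. These properties survive the perturbation and dilation in the proof of Proposition \ref{treediv}.

In \eqref{deff}, replace each exponential $e^{i\xi\cdot x}$ by $v(\xi)e^{i\xi\cdot x}$. Choose $\delta$ small compared with $(\sum_k|\widehat G(k)|)^{-1}$. The new function and its partial sums then differ by at most $1$ from $v_0$ times the old ones. Lemma \ref{baire} finishes the proof.

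\section{The Schr\"odinger maximal function on a manifold}\label{s8}

In this section $e^{it\Delta}f$ solves $iu_t+\Delta u=0$.

\subsection{The upper bound}
We use the estimate of \cite{DGL,DZ}: on $\R^d$, for $\sigma>\frac d{2(d+1)}$,
\[
\big\|\sup_{0\le t\le1}|e^{it\Delta}v|\big\|_{L^2(B(0,1))}\lesssim\|v\|_{H^\sigma}.
\]
Take $\sigma<1$, and put $r=N^{-1/3}$, $T=r/N$ and $\|v\|_*=\|v\|_2+N^{-1}\|\nabla v\|_2$. Since $T\le r^2$, rescaling gives
\begin{equation}\label{DZr}
\big\|\sup_{0\le t\le T}|e^{it\Delta}v|\big\|_{L^2(B(0,r))}\lesssim(rN)^\sigma\|v\|_* .
\end{equation}

Let $f\in L^2(X)$ have frequencies $\lambda_j\le N$, and put $u=e^{it\Delta_g}f$. Cover $X$ by balls $B$ of radius $r$ whose doubles have bounded overlap. Let $\chi_B$ be a cutoff adapted to $2B$ and equal to $1$ on $B$.

In normal coordinates, the coefficients of $\Delta_g$ of orders two and one differ from the Euclidean ones by $O(r^2)$ and $O(r)$. Put $v_B=\chi_Bu$ and $F_B=(i\partial_t+\Delta_{\R^d})v_B$. Since $r^2N^2=N/r=1/T$, for each $t$ we have
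\[
\sum_B\|v_B(t)\|_*^2\lesssim\|f\|_2^2,\qquad\sum_B\|F_B(t)\|_*^2\lesssim T^{-2}\|f\|_2^2 .
\]
On any time interval $I$ of length $T$, Duhamel's formula, Minkowski's inequality and \eqref{DZr} give
\[
\big\|\sup_{t\in I}|u|\big\|_{L^2(X)}\lesssim(rN)^\sigma\|f\|_2 .
\]
Summing squares over $O(1/T)$ intervals bounds the maximal function on $[-1,1]$ by $N^{\frac23(1+\sigma)}\|f\|_2$. The exponent tends to $1-\frac1{3(d+1)}$ as $\sigma$ decreases to $\frac d{2(d+1)}$. A dyadic decomposition and the density of smooth functions give the upper bound in Theorem \ref{schr}.

\subsection{The lower bound}
We combine a wave packet that does not disperse with a drifting lattice, in the spirit of \cite{Bo,LR}. Put $m=d-4$ and $\omega=(1,2^{1/3},2^{2/3})$. Let $X=X'\times\T^m$, where the closed $4$-manifold $X'$ contains $B(0,10)\times\T\subset\R^3\times\T$ with the metric
\[
dx^2+\kappa(x)^2dy^2,\qquad\kappa=\Big(1+\sum_j\omega_j^2x_j^2\Big)^{-1/2}.
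\]
Put $H=-\Delta_x+N^2\sum_j\omega_j^2x_j^2$ and $Q=\kappa^{-1/2}\Delta_x\kappa^{1/2}$. Then
\[
-\Delta\big(\kappa^{-1/2}\phi(x)e^{iNy}\big)=\kappa^{-1/2}e^{iNy}(H+N^2+Q)\phi .
\]
The equation $i\phi_t=H\phi$ has a coherent state solution with
\[
|\phi(x,t)|=N^{3/4}\exp\Big(-\frac N2\sum_j\omega_j(x_j-\Gamma_j(t))^2\Big),\qquad\Gamma_j(t)=\cos(2N\omega_jt).
\]
Take $\zeta\in C_c^\infty(B(0,10))$ equal to $1$ on $B(0,5)$, and put
\[
U=\zeta\kappa^{-1/2}\phi\,\exp\Big(iNy-iN^2t-i\int_0^tQ(\Gamma(s))\,ds\Big).
\]
Up to exponentially small terms, $(i\partial_t+\Delta)U=(Q(\Gamma(t))-Q(x))U$. This has $H^l$ norm $O(N^{l-1/2})$ for $l=0,2$.

Since $\omega$ is a basis of a cubic field, $|n\cdot\omega|\gtrsim|n|^{-2}$ for nonzero $n\in\Z^3$. So the linear flow in direction $\omega$ becomes $\delta$-dense in $\T^3$ within time $O(\delta^{-2})$ \cite{BGW}. Thus every $x\in(-1,1)^3$ is within $O(N^{-1/2})$ of $\Gamma(t_x)$ for some $t_x\in[0,\frac12]$. As $|\Gamma'|\lesssim N$,
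\begin{equation}\label{Ubig}
|U(x,y,t)|\gtrsim N^{3/4}\qquad\text{for }t_x\le t\le t_x+N^{-3/2}.
\end{equation}

If $m=0$, put $V=1$. Otherwise, let $N$, $L$ and a large constant $C_0$ be powers of two. Put $B=C_0L$ and $D=N/L$, and choose $L\sim N^{1/(2m+4)}$ so that $2\pi B^m/D^2\le\frac12N^{-3/2}$. Then $v=\frac D2(B^{-1},\dots,B^{-m})$ lies in $\Z^m$. Define the exact solution
\[
V(z,t)=L^{-m/2}\sum_{n\in\{0,\dots,L-1\}^m}e^{i(v+Dn)\cdot z-it|v+Dn|^2}
\]
on $\T^m$. At a time $t=2\pi a/D^2$ with $a\in\Z$,
\[
|V(z,t)|=L^{-m/2}\Big|\sum_ne^{in\cdot(Dz-2\pi a(B^{-1},\dots,B^{-m}))}\Big| .
\]
As $a$ runs through $B^m$ consecutive integers, its last $m$ digits in base $B$ take all possible values. So for every $z$, one such $a$ makes each coordinate of $Dz-2\pi a(B^{-1},\dots,B^{-m})$ at most $2\pi/B$ modulo $2\pi$. At that time $|V|\gtrsim L^{m/2}$. These times fit inside the interval in \eqref{Ubig}. Therefore, on $\Omega=(-1,1)^3\times\T\times\T^m$,
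\[
\sup_{0<t<1}|UV|\gtrsim N^{3/4}L^{m/2}\sim N^{s_*},\qquad s_*=1-\frac1{2(d-2)} .
\]

Let $f_0=UV|_{t=0}$, so that $\|f_0\|_{H^s}\lesssim N^s$ for $0\le s\le2$. By Duhamel's formula, $E=e^{it\Delta}f_0-UV$ satisfies $\|E\|_2\lesssim N^{-1/2}$ and $\|E_t\|_2\lesssim N^{3/2}$ for $0\le t\le1$. Since $\sup_t|E|^2\le2\int_0^1|EE_t|\,dt$, we get $\|\sup_t|E|\|_2\lesssim N^{1/2}$. So $\sup_{0<t<1}|e^{it\Delta}f_0|\gtrsim N^{s_*}$ on at least half of $\Omega$.

It remains to make the times small. Let $0\le s<s_*$, $\delta=(s_*-s)/4$ and $K=\lceil N^\delta\rceil$. With independent random signs, put
\[
f_N=N^{-s-2\delta}\sum_{j=0}^{K-1}\pm\,e^{i(j/K)\Delta}f_0 .
\]
Then $\|f_N\|_{H^s}\lesssim N^{-\delta}$. At any given point and time, the modulus of the evolved sum is at least that of any given term with probability at least $\frac12$. So for some choice of signs and large $N$, there is a finite set $\mathcal I_N\subset(0,1/K]$ such that
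\[
\max_{t\in\mathcal I_N}|e^{it\Delta}f_N|\ge N^\delta
\]
on at least a fifth of $\Omega$.

Finally put $f=\sum_jf_{N_j}\in H^s$, with $N_j$ increasing rapidly. At the times in $\mathcal I_{N_j}$, the earlier terms are smooth, so they contribute a bound independent of $N_j$. The maximum of the later terms over this finite set is as small in $L^2$ as we wish. So $\max_{t\in\mathcal I_{N_j}}|e^{it\Delta}f|\ge\frac12N_j^\delta$ on at least a sixth of $\Omega$, for every $j$. List $\bigcup_j\mathcal I_{N_j}$ as a sequence $t_n\to0$. Then $e^{it_n\Delta}f$ is unbounded on a set of positive measure. This completes the proof of Theorem \ref{schr}.

\end{document}
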